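# The de Rham–Witt complex of an arithmetic $\mathcal D$-module

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the de Rham–Witt complex, up to isogeny, to arbitrary projective varieties in characteristic $p$ with coefficients in any holonomic arithmetic $\mathcal D$-module with Frobenius. The result plays the part of the filtered de Rham complex of a mixed Hodge module. Its graded pieces are linear over the Witt vectors, compute the slope decomposition of cohomology, and are compatible with projective direct images. We prove that they satisfy the Kodaira–Saito vanishing theorem, with no hypothesis on $p$, liftability, singularities or ramification. Applications include a decomposition theorem for direct images of Hodge–Witt sheaves and a de Rham–Witt complex for intersection cohomology.

## 1. Introduction

### 1.1. Coefficients for the de Rham–Witt Complex

Fix a perfect field $k$ of characteristic $p$. For a smooth projective variety $Y$ over $k$, Bloch and Illusie [Il] identified $H^j(Y,W\Omega^i_Y)[1/p]$ with the part of $H^{i+j}_{\rm crys}(Y)[1/p]$ having slopes in $[i,i+1)$. In this sense the de Rham–Witt complex supplies a Hodge theory in characteristic $p$. Bhatt, Lurie and Mathew [BLM] showed how to recover it from crystalline cochains and their Frobenius by homological algebra alone.

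Over $\mathbf C$, much of the force of Hodge theory comes from its extension to coefficients [Sa]. The de Rham complex of a mixed Hodge module has a filtration with $\mathcal O$-linear graded pieces. These pieces commute with projective direct images, lie in degrees $\le0$, and satisfy a Kodaira vanishing theorem. We establish the corresponding statements in characteristic $p$.

The $p$-adic counterparts of perverse sheaves on a projective variety $X$ are Berthelot's holonomic $F$-$\mathcal D^\dagger$-modules supported on $X$. They form an abelian category $\mathrm{Hol}(X)$, which contains the intermediate extension of every overconvergent $F$-isocrystal on a smooth subvariety. We normalize the de Rham complex $\mathrm{DR}(\mathcal M)$ to end in degree zero. For a line bundle $L$ on $X$, let $[L]$ be the invertible $W\mathcal O_X$-module defined by the Teichmüller lifts of its transition functions.

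**Theorem 1.1.1.** *Let $X$ be a projective variety and $\mathcal M\in\mathrm{Hol}(X)$. In the derived category, $\mathrm{DR}(\mathcal M)$ has a finite decreasing filtration, functorial and exact in $\mathcal M$, whose graded pieces $W\mathrm{DR}^i(\mathcal M)$ are complexes of $W\mathcal O_X[1/p]$-modules. They have the following properties.*

1. *The group $H^j(X,W\mathrm{DR}^i(\mathcal M))$ is the part of $H^j(X,\mathrm{DR}(\mathcal M))$ with slopes in $[i,i+1)$.*
2. *If $\mathcal M$ restricts to the constant coefficient on a smooth open subset $Y$ of pure dimension $d$, then $W\mathrm{DR}^{i-d}(\mathcal M)|_Y\simeq W\Omega^i_Y[1/p][d-i]$.*
3. *For a morphism $f\colon X\to X'$ of projective varieties, $Rf_*W\mathrm{DR}^i(\mathcal M)$ has a finite increasing filtration with graded pieces $W\mathrm{DR}^i(\mathcal H^jf_+\mathcal M)[-j]$.*

The main result is the following.

**Theorem 1.1.2** (Kodaira–Saito vanishing). *Let $X$ be a projective variety, $L$ an ample line bundle on $X$, and $\mathcal M\in\mathrm{Hol}(X)$. For every $i$:*

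1. *$\mathcal H^jW\mathrm{DR}^i(\mathcal M)=0$ for $j>0$.*
2. *$H^j(X,W\mathrm{DR}^i(\mathcal M)\otimes[L])=0$ for $j>0$.*
3. *$H^j(X,W\mathrm{DR}^i(\mathcal M)\otimes[L]^{-1})=0$ for $j<0$.*

*If $\mathcal M\ne0$, then $\mathcal H^0W\mathrm{DR}^i(\mathcal M)\neq0$ for some $i$.*

Caro's hard Lefschetz theorem lets us split the filtration on a direct image.

**Theorem 1.1.3.** *Suppose that $k$ is finite and $\mathcal M$ is $\iota$-pure. For $f$ as above, there is a $W\mathcal O_{X'}$-linear isomorphism*
$$Rf_*W\mathrm{DR}^i(\mathcal M)\simeq\bigoplus_jW\mathrm{DR}^i(\mathcal H^jf_+\mathcal M)[-j].$$

Here are two consequences for constant coefficients.

**Corollary 1.1.4.** *Let $X$ be an irreducible projective variety of dimension $d$. The sheaves $W\Omega^i[1/p]$ on its smooth locus extend to complexes of $W\mathcal O_X$-modules $IW\Omega^i_X$ such that*
$$H^j(X,IW\Omega^i_X)=IH^{i+j}(X)_{[i,i+1)}.$$
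*For $L$ ample, $H^j(X,IW\Omega^i_X\otimes[L])=0$ when $i+j>d$, and $H^j(X,IW\Omega^i_X\otimes[L]^{-1})=0$ when $i+j<d$. If $k$ is finite, then $IW\Omega_X^i$ is a direct summand of $Rf_*W\Omega^i_Y[1/p]$ for every projective resolution $f\colon Y\to X$.*

**Corollary 1.1.5.** *Let $f\colon Y\to X$ be a projective morphism of quasi-projective varieties, with $Y$ smooth and connected. Then*
$$\max\{\,i+j: R^jf_*W\Omega_Y^i[1/p]\ne0\,\}=\dim(Y\times_XY).$$

**Warning 1.1.6.** This is a theory up to isogeny, and it does not provide integral coefficients for crystalline cohomology. Torsion does violate the bound in Theorem 1.1.2(1), already over a point: a supersingular K3 surface has $H^3_{\rm crys}=0$, while $H^2(W\Omega^1)$ is infinite dimensional over $k$ [Il, II.7.2].

### 1.2. Overview of the Construction

Katz observed that $W_n\Omega^j$ is the $j$th cohomology sheaf of the de Rham complex of a lift, reduced modulo $p^n$ ([IR, III.1], [BLM, Proposition 2.7.1]). We assemble these reductions into a single complex before passing to cohomology.

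Embed $X$ in a projective space. By a theorem of Berthelot, $\mathcal M$ descends to a coherent module $M$ over the differential operators of level zero. The inverse of Frobenius acts on $\mathrm{DR}(M)$ through a Cartier operator $\psi$. Choose a lattice $M^\circ$ and form
$$\mathrm{DR}(M)^w=\Big(\prod_{n\ge0}\mathrm{DR}(M^\circ)/p^n\Big)[1/p].$$
The Witt vectors act on this complex through their ghost components. If $S$ denotes the shift in $n$, we set
$$W\mathrm{DR}^i(\mathcal M)=\mathrm{fib}\big(1-p^i\psi S\ \big|\ \mathrm{DR}(M)^w\big).$$

This complex visibly lies in degrees $\le1$. The difficulty in Theorem 1.1.2 is degree $1$, where torsion of the kind in Warning 1.1.6 could accumulate with unbounded exponent. We must solve the equations $x_n-p^i\psi(x_{n+1})=b_n$ with bounded denominators. This is easy in two cases: when $p^i\psi$ is contracting, and when $M$ is generated by sections having bounded backward orbits under $p^i\psi$. In §4 we prove by a compactness argument that every $M$ is a finite extension of modules of these two kinds.

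**Remark 1.2.1** (Earlier work). De Rham–Witt complexes with coefficients in crystals were introduced by Étesse [Et]. Fernando [Fe] treats unit-root coefficients by the method of [BLM]. For constant coefficients on singular varieties, Berthelot, Bloch and Esnault [BBE] describe the part of slope $<1$. The closest vanishing theorems are those of Tanaka [Ta] and Baudin [Ba], for Witt structure sheaves and Witt canonical sheaves on smooth varieties. Dodd [Do], building on Ekedahl's gauges, develops an integral theory of $\mathcal D$-modules in which the filtration is part of the data. Here it is determined by Frobenius.

Several ideas in the proofs are borrowed. Compactness of $\psi$ goes back to Dwork, and bounded $\psi$-compatible sequences are familiar from Colmez's work on $(\varphi,\Gamma)$-modules. The dichotomy in §4.2 is modeled on the finiteness theorems of Gabber and Blickle–Böckle for Cartier modules [BB]. The use of regularity to generate Frobenius pushforwards is due to Keeler [Ke].

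### 1.3. Notation and Terminology

Write $W=W(k)$, with Frobenius $\sigma$. The symbols $\mathfrak P$ and $\mathfrak Q$ denote $p$-adic completions of products of projective spaces over $W$, with special fibers $P$ and $Q$. We put $N=\dim P$.

Let $\varphi$ be the Frobenius lift that raises homogeneous coordinates to the $p$th power. A *standard chart* is a product of the usual affine charts. It has coordinates with $\varphi(x_j)=x_j^p$. An open set is *small* if it is affine and lies in a standard chart. Every line bundle $\mathcal L$ on $\mathfrak P$ has an isomorphism $\varphi^*\mathcal L=\mathcal L^p$ under which $\varphi(e)=e^p$ for monomial sections $e$.

A map of complexes of presheaves is an *isogeny* if a single power of $p$ kills the cohomology of its cone on all small opens. We write $\mathcal D^{(m)}$ for Berthelot's $p$-adically complete differential operators of level $m$, and $\mathcal D=\mathcal D^{(0)}$. A subscript $\mathbf Q$ inverts $p$. For a left module $A$, we let $A_\omega=\Omega^N\otimes A$ be the associated right module.

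### 1.4. Prerequisites

Besides Theorem 2.1.2 below, we use the following results.

* **(P1)** [B1, §§3.3–3.5], [B2, §4.4]. For $U$ affine, $\mathcal D^{(m)}(U)$ is Noetherian of finite global dimension. Coherent modules on $U$ correspond to finitely generated modules. They are acyclic, $p$-adically complete, and quasi-coherent modulo $p^n$. A coherent $\mathcal D_{\mathbf Q}^{(m)}$-module $M$ has a *lattice*, that is, a coherent $\mathcal D^{(m)}$-submodule $M^\circ$ with $M^\circ[1/p]=M$. The maps $\mathcal D_{\mathbf Q}\to\mathcal D^{(m)}_{\mathbf Q}$ are flat.
* **(P2)** [B3, §§3.5, 4.2, 4.3]. Direct image along $\mathfrak P\times\mathfrak Q\to\mathfrak P$ preserves coherence. After inverting $p$, it commutes with raising the level. It is computed by the relative de Rham complex at level zero, and at every level after inverting $p$.
* **(P3)** [V1], [V2]. If $\mathcal M$ is holonomic, then $\mathcal Ext^j(\mathcal M,\mathcal D^\dagger_{\mathbf Q})=0$ for $j\ne N$. On perfect complexes of $\mathcal D/p^n$-modules, $R\Gamma(P,\mathrm{DR}(-))$ carries $\mathcal D$-module duality to $W/p^n$-linear duality.
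* **(P4)** [C1], [C2], [AC, §1]. Holonomic $F$-modules on $\mathfrak P$ are overholonomic, so they belong to a six-functor formalism with intermediate extensions. Near a generic point of its support, such a module is the direct image of a convergent $F$-isocrystal. For $X\subset P\times Q$ embedding into $P$, direct image along the projection is a $t$-exact equivalence between the categories of overholonomic complexes supported on $X$.
* **(P5)** [C3, Theorem 2.7], [AC, §4]. Let $k$ be finite, $\mathcal M$ be $\iota$-pure, and $f$ be projective. The $j$th power of a relative hyperplane class induces $\mathcal H^{-j}f_+\mathcal M\simeq\mathcal H^jf_+\mathcal M(j)$. These modules are semisimple after forgetting Frobenius.

## 2. Cartier $\mathcal D$-Modules

Our inductive arguments need a category with more subobjects than $\mathrm{Hol}(X)$. This section introduces it and studies the operator $\psi$.

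### 2.1. Descent to Level Zero

**Definition 2.1.1.** A *Cartier $\mathcal D$-module* on $\mathfrak P$ is a coherent left $\mathcal D_{\mathbf Q}$-module $M$ with a $\mathcal D_{\mathbf Q}$-linear map $\gamma\colon M\to\varphi^*M$.

Since $\varphi$ is flat, these objects form an abelian category, and each is Noetherian by (P1). For any lattice there is an integer $c\geq0$ with $p^c\gamma(M^\circ)\subset\varphi^*M^\circ$.

**Theorem 2.1.2** (Berthelot [B2, 4.1.3, 4.5.4]). *The functor $\varphi^*$ is an equivalence from coherent $\mathcal D^{(m)}_{\mathbf Q}$-modules to coherent $\mathcal D^{(m+1)}_{\mathbf Q}$-modules. Call a Cartier $\mathcal D$-module* unit *if $\gamma$ induces an isomorphism $\mathcal D^{(1)}_{\mathbf Q}\otimes M\simeq\varphi^*M$. In that case $\mathcal D^{(m)}_{\mathbf Q}\otimes M\simeq\varphi^{m*}M$ for all $m$. The functor $M\mapsto\mathcal D^\dagger_{\mathbf Q}\otimes M$ is an equivalence from unit Cartier $\mathcal D$-modules to coherent $F$-$\mathcal D^\dagger_{\mathbf Q}$-modules. The same statements hold on open subsets of $\mathfrak P$.*

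(For $p=2$, apply the equivalence at level one and then descend along the fixed lift $\varphi$ by [B2, 2.3.6].) We call $M$ the *root* of $\mathcal D^\dagger_{\mathbf Q}\otimes M$. Passage to the root is exact and preserves supports.

### 2.2. The Cartier Operator

**Construction 2.2.1.** The trace $\mathrm{Tr}\colon\varphi_*\Omega^\bullet\to\Omega^\bullet$ is the map of complexes given on a standard chart by
$$\mathrm{Tr}(a\,x^\alpha\,d\log x_I)=\begin{cases}p^{N-|I|}\sigma^{-1}(a)\,x^{\alpha/p}\,d\log x_I&\text{if }p\mid\alpha,\\0&\text{otherwise.}\end{cases}$$
In degree $N$ it is the trace of Grothendieck duality.

For a Cartier $\mathcal D$-module $M$, let $\mathrm{DR}(M)=\Omega^{\bullet+N}\otimes M$, which ends with $M_\omega$ in degree zero. Define $\psi$ as the composite
$$\mathrm{DR}(M)\xrightarrow{\gamma}\mathrm{DR}(\varphi^*M)\xrightarrow{\mathrm{Tr}}\mathrm{DR}(M).$$
It is a map of complexes, and
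$$\psi(\varphi^*\eta\wedge\xi)=\eta\wedge\psi(\xi).\tag{1}$$

**Proposition 2.2.2.** *For every $e\geq0$, the image of $\psi\colon\varphi_*M^\circ_\omega\to M_\omega/p^eM^\circ_\omega$ is a coherent $\mathcal O$-module.*

*Proof.* On a standard chart, the formula for the trace gives
$$\psi(\xi\,\partial_j)=\psi(\xi\,x_j^{p-1})\cdot p\partial_j\qquad(\xi\in M_\omega).$$
By induction on the order of a differential operator $\Delta$, it follows that
$$\psi(\xi\Delta)\in\sum_\beta\psi(\xi\mathcal O)\,(p\partial)^\beta.$$
Let $\xi_1,\dots,\xi_r$ generate $M_\omega^\circ$ over $\mathcal D$. Then $G=\sum_\nu\psi(\xi_\nu\mathcal O)$ is a finitely generated $\mathcal O$-submodule of $p^{-c}M^\circ_\omega$. The image in question is quasi-coherent. It is contained in the image of $G\cdot\mathcal D_{\le e+c}$, where $\mathcal D_{\le e+c}$ denotes the operators of order at most $e+c$. Hence it is coherent. ∎

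**Proposition 2.2.3.** *If $M$ is the root of $\mathcal M$, then $\mathrm{DR}(M)\to\mathrm{DR}(\mathcal M)$ is a quasi-isomorphism, and $p^c\psi$ is an isogeny of $\mathrm{DR}(M^\circ)$.*

This follows by combining the next two lemmas.

**Lemma 2.2.4.** *Let $A$ be a coherent $\mathcal D$-module, and let $A_m$ be $\mathcal D^{(m)}\otimes A$ modulo torsion. Then $\mathrm{DR}(A)\to\mathrm{DR}(A_m)$ is an isogeny.*

*Proof.* Work on a standard chart, and first take $A=\mathcal D$. The complex $\mathrm{DR}(\mathcal D^{(m)})$ is the Koszul complex of left multiplication by the $\partial_j$. In one variable, the basis elements $\partial^{\langle b\rangle}=\frac{\lfloor b/p^m\rfloor!}{b!}\partial^b$ satisfy $\partial\cdot\partial^{\langle b\rangle}=c_b\,\partial^{\langle b+1\rangle}$, with $c_b$ dividing $p^m$ in $\mathbf Z_p$. Writing operators with their coefficients on the right, we see that $\mathrm{DR}(\mathcal D^{(m)})$ is the direct sum of $\Omega^N$ and a complex on which $p^m$ is null-homotopic. This settles the case $A=\mathcal D$.

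In general, take a finite projective resolution $E\to A$. By flatness, the cone of $\mathcal D^{(m)}\otimes E\to A_m$ has coherent torsion cohomology, which is killed by a power of $p$. So the claim follows from the case of the terms of $E$. ∎

**Lemma 2.2.5.** *Let $A$ be a $p$-adically complete, $p$-torsion-free module with integrable connection. Then $\mathrm{Tr}\colon\mathrm{DR}(\varphi^*A)\to\mathrm{DR}(A)$ is an isogeny. So is the partial trace, in the variables of $\mathfrak Q$, on relative de Rham complexes for $\mathfrak P\times\mathfrak Q\to\mathfrak P$.*

*Proof.* On a small open, decompose the source according to the class of the exponent $\alpha$ modulo $p$. If $\alpha_j\not\equiv0$, the Lie derivative along $x_j\partial_j$ on that summand is congruent to $\alpha_j$ modulo $p$. It is therefore both invertible and null-homotopic, so the summand is acyclic. On the summand $\alpha\equiv0$, the trace is injective with cokernel killed by $p^N$. The relative case is identical. ∎

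For unit $M$ we call $\psi^{-1}$ the *Frobenius* of $H^j(P,\mathrm{DR}(M))$. It equals $p^{-N}\gamma^{-1}\varphi^*$, so our normalization includes the Tate twist by $N$.

## 3. The de Rham–Witt Complex of a Cartier $\mathcal D$-Module

We now construct the functors $W\mathrm{DR}^i$ and prove Theorem 1.1.1.

### 3.1. Construction of $W\mathrm{DR}^i$

**Notation 3.1.1.** For $A=A^\circ[1/p]$ with $A^\circ$ torsion-free, put
$$A^b=\Big(\prod_{n\ge0}A^\circ\Big)[1/p],\qquad A^w=\Big(\prod_{n\ge0}A^\circ/p^n\Big)[1/p].$$
Both carry the shift $(Sa)_n=a_{n+1}$. The map $\mu(a)_n=p^na_n$ gives an exact sequence
$$0\to A^b\xrightarrow{\mu}A^b\to A^w\to0,$$
and $S\mu=p\mu S$.

We apply these operations to sections over affine opens. They are exact, do not depend on the lattice, and carry isogenies to quasi-isomorphisms. The terms of $\mathrm{DR}(M)^b$ and $\mathrm{DR}(M)^w$ are sheaves that are acyclic on affine opens, because Čech complexes commute with products and with inverting $p$. In particular, taking hypercohomology commutes with the products above.

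**Construction 3.1.2.** For a Cartier $\mathcal D$-module $M$ and $i\in\mathbf Z$, define
$$\mathrm{Fil}^i(M)=\mathrm{fib}\big(1-p^i\psi S\mid\mathrm{DR}(M)^b\big),\qquad W\mathrm{DR}^i(M)=\mathrm{fib}\big(1-p^i\psi S\mid\mathrm{DR}(M)^w\big).$$
Here $\mathrm{fib}$ is the shifted mapping cone. These are exact functors to complexes of sheaves. The map $\mu$ gives exact sequences
$$0\to\mathrm{Fil}^{i+1}(M)\to\mathrm{Fil}^i(M)\to W\mathrm{DR}^i(M)\to0,\tag{2}$$
and $a\mapsto a_0$ gives compatible maps $\mathrm{Fil}^i(M)\to\mathrm{DR}(M)$.

The ghost components $w_n(f)=\sum_{j\le n}p^j\tilde f_j^{\,p^{n-j}}$, where $\tilde f_j$ lifts $f_j$, define ring maps $W\mathcal O_P\to\mathcal O_{\mathfrak P}/p^n$. Modulo $p^n$ they satisfy
$$dw_n(f)=0,\qquad w_{n+1}(f)=\varphi(w_n(f))=w_n(Ff).$$
Let $f$ act on the $n$th factor of $\mathrm{DR}(M)^w$ by $w_n(f)$. This action commutes with the differential and, by (1), with $\psi S$. Thus $W\mathrm{DR}^i(M)$ is a complex of $W\mathcal O_P[1/p]$-modules.

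For a coherent $F$-$\mathcal D^\dagger_{\mathbf Q}$-module, we apply these constructions to its root.

**Proposition 3.1.3.** *If $M$ is supported on a closed subvariety $X$, then the action of $W\mathcal O_P$ factors through $W\mathcal O_X$. For every line bundle $L$ on $X$,*
$$R\Gamma(X,W\mathrm{DR}^i(M)\otimes[L])\simeq R\Gamma(X,W\mathrm{DR}^i(M)\otimes[L^p]).$$

*Proof.* Let $J\subset\mathcal O_{\mathfrak P}$ be the ideal of $X$. A power of $J$ kills local generators of $M^\circ/p$, and $p$th powers of functions are central in $\mathcal D/p$. Hence
$$J^rM^\circ\subset pM^\circ\tag{3}$$
for some $r$. If $f\in W\mathcal O_P$ vanishes on $X$, then
$$w_n(f)M^\circ\subset\sum_{j\le n}p^{\,j+\lfloor p^{n-j}/r\rfloor}M^\circ\subset p^{n-C}M^\circ,$$
with $C$ independent of $n$. So $f$ acts by zero on $\mathrm{DR}(M)^w$.

On $\prod\mathrm{DR}(M^\circ)/p^n$, the shift is surjective with kernel killed by $p$. It therefore gives an isomorphism $W\mathrm{DR}^i(M)\simeq F_*W\mathrm{DR}^i(M)$. The second assertion follows from the projection formula, since $F^*[L]=[L^p]$. ∎

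### 3.2. The Slope Filtration

**Proposition 3.2.1.** *Let $M$ be unit. Then $\mathrm{Fil}^i(M)$ is acyclic for $i\gg0$, and $\mathrm{Fil}^i(M)\to\mathrm{DR}(M)$ is a quasi-isomorphism for $i\ll0$. For every $i$, the group $H^j(P,\mathrm{Fil}^i(M))$ maps isomorphically onto the part of $H^j(P,\mathrm{DR}(M))$ with slopes $\ge i$.*

*Proof.* For an abelian group $H$, write $H^b=(\prod H)[1/p]$. We use the following observation.

$(*)$ Suppose that $\Psi$ acts on $H^b$ as the inverse of an endomorphism $v$ of $H$. Then $1-\Psi S=\Psi(v-S)$ is surjective, and $a\mapsto a_0$ identifies its kernel with $H[1/p]$.

For $i>c$, the operator $p^i\psi$ is divisible by $p$ on $\mathrm{DR}(M^\circ)$, so $1-p^i\psi S$ is invertible.

Now let $H$ be a cohomology group of $\mathrm{DR}(M^\circ)$ on a small open. By Proposition 2.2.3, there is an endomorphism $u$ of $H$ with $u\circ p^c\psi=p^c\psi\circ u=p^e$, where $e$ is independent of the open set. For $i\le c-e$, we can apply $(*)$ with $\Psi=p^i\psi$ and $v=p^{c-e-i}u$. This proves the first sentence.

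By (P2), the cohomology of $R\Gamma(P,\mathrm{DR}(M^\circ))$ is finitely generated. Hence $H^j(P,\mathrm{DR}(M)^b)$ is the space of bounded sequences in the $F$-isocrystal $V=H^j(P,\mathrm{DR}(M))$. On $V_{<i}$, the operator $p^i\psi$ is topologically nilpotent, so $1-p^i\psi S$ is invertible. On $V_{\ge i}$, its inverse preserves a lattice, so $(*)$ applies. ∎

### 3.3. Direct Images

**Proposition 3.3.1.** *Let $\pi\colon\mathfrak P\times\mathfrak Q\to\mathfrak P$ be the projection, and let $M$ be a Cartier $\mathcal D$-module supported on $X\times Q$. Each $\mathcal H^j\pi_+M$ is a Cartier $\mathcal D$-module. As a complex of $W\mathcal O_X$-modules, $R\pi_*W\mathrm{DR}^i(M)$ has a finite increasing filtration with graded pieces $W\mathrm{DR}^i(\mathcal H^j\pi_+M)[-j]$. If $M$ is the root of $\mathcal M$, then $\mathcal H^j\pi_+M$ is the root of $\mathcal H^j\pi_+\mathcal M$.*

*Proof.* Let $C$ be the Čech complex of $\Omega_\pi^{\bullet+\dim Q}\otimes M^\circ$ for the standard charts of $Q$. By (P2), it is a bounded complex of torsion-free $\mathcal D_{\mathfrak P}$-modules with coherent cohomology, representing $\pi_+M^\circ$. Composing $p^c\gamma$ with the partial trace gives a map $C\to\varphi^*C$. Dividing by $p^c$ gives the Cartier structures on the cohomology.

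The formulas of Construction 3.1.2 make sense for $C$ and its truncations. The trace on the product is the composite of the two partial traces, so $W\mathrm{DR}^i(C)$ is the Čech complex computing $R\pi_*W\mathrm{DR}^i(M)$. Filter it by the subcomplexes $W\mathrm{DR}^i(\tau^{\le j}C)$.

The quotient $\tau^{\le j}C/\tau^{\le j-1}C$ has torsion-free terms, and its map to $(\mathcal H^jC/\text{torsion})[-j]$ is an isogeny. This identifies the graded pieces. Condition (3) passes from $M^\circ$ to $C$, to its truncations, and to their quotients. Hence all these complexes are $W\mathcal O_X$-linear.

Finally, suppose that $M$ is unit. By (P2) and Lemma 2.2.5,
$$\mathcal D^{(1)}_{\mathbf Q}\otimes\pi_+M\simeq\pi_+(\mathcal D_{\mathbf Q}^{(1)}\otimes M)\simeq\pi_+\varphi^*M\simeq\varphi^*\pi_+M.$$
So the cohomology modules are unit by flatness. Their extensions to $\mathcal D^\dagger_{\mathbf Q}$ are the $\mathcal H^j\pi_+\mathcal M$, again by (P2). ∎

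**Remark 3.3.2.** We always give $\pi_+\mathcal M$ the Frobenius structure induced by the partial trace $\pi_+\varphi^*\simeq\varphi^*\pi_+$. Two embeddings of $X$ can be compared through their product. By (P4) and Proposition 3.3.1, the complexes $W\mathrm{DR}^i(\mathcal M)$ for $\mathcal M\in\mathrm{Hol}(X)$ are then independent of the embedding, up to isomorphism.

### 3.4. Comparison with the Classical de Rham–Witt Complex

Let $Y$ be smooth of pure dimension $d$ and closed in an open subset of $P$. Its constant coefficient $\mathcal B_Y$ is glued from the direct images of $\mathcal O_{\mathfrak Y,\mathbf Q}$, for local smooth lifts $\mathfrak Y\subset\mathfrak P$. Its fundamental class $[Y]\in\mathcal H^{-d}\mathrm{DR}(\mathcal B_Y)$ corresponds locally to $1\in\mathcal O_{\mathfrak Y}$. We normalize the Tate twist so that $\psi[Y]=p^d[Y]$.

**Proposition 3.4.1.** *On an open set where $M$ is the root of $\mathcal B_Y$, there is a canonical isomorphism $W\mathrm{DR}^{i-d}(M)\simeq W\Omega^i_Y[1/p][d-i]$.*

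*Proof.* For a smooth formal scheme $\mathfrak Z$ with special fiber $Z$, the map $F^n$ induces a multiplicative isomorphism
$$W_n\Omega^j_Z\simeq\mathcal H^j(\Omega^\bullet_{\mathfrak Z}/p^n)$$
by [BLM, 2.7.1, 4.2.4, 4.4.12]. It equals $w_n$ in degree zero and carries $d$ to the Bockstein, so it is natural in $\mathfrak Z$. Reduction from $p^{n+1}$ to $p^n$ corresponds to $F$. Put $\mathcal R^j_Z=(\prod_nW_n\Omega^j_Z)[1/p]$.

Multiplication by $[Y]$ gives a $W\mathcal O_P$-linear map $\mathcal R^j_P\to\mathcal H^{j-d}(\mathrm{DR}(M)^w)$. We claim that it induces an isomorphism
$$\mathcal R^j_Y\simeq\mathcal H^{j-d}(\mathrm{DR}(M)^w).$$
This is a local statement. The module $M$ and the level zero direct image of $\mathcal O_{\mathfrak Y,\mathbf Q}$ become isomorphic over $\mathcal D^\dagger_{\mathbf Q}$, hence over some $\mathcal D^{(m)}_{\mathbf Q}$. By Lemma 2.2.4, $\mathrm{DR}(M^\circ)$ is connected to $\Omega^\bullet_{\mathfrak Y}[d]$ by $\Omega_{\mathfrak P}^\bullet$-linear isogenies, under which $[Y]$ corresponds to a nonzero constant. This proves the claim.

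Define operators on $\mathcal R^j_Y$ by $(Rx)_n=\mathrm{Res}(x_{n+1})$ and $(Tx)_n=p\tilde x_{n-1}$. Here $\tilde x_{n-1}\in W_n\Omega^j_Y$ is any lift of $x_{n-1}$; the choice is immaterial because $p$ kills the kernel of restriction. Then
$$RT=TR=p,\qquad\varphi^*R=p^jS.$$
By (1), $\psi\varphi^*$ acts as $p^d$. Hence $p^{i-d}\psi S$ acts on $\mathcal R^j_Y$ as $p^{i-j}R$. There are three cases.

* If $i>j$, then $1-p^{i-j}R$ is invertible by $p$-adic completeness.
* If $i=j$, then $1-R$ is surjective with kernel $W\Omega^i_Y[1/p]$.
* If $i<j$, then $1-p^{i-j}R=-p^{i-j}R\,(1-p^{j-i-1}T)$. This is invertible because $T$ raises the index $n$.

The proposition follows. ∎

*Proof of Theorem 1.1.1.* The filtration and assertion (1) follow from the sequence (2) and Propositions 2.2.3, 3.1.3 and 3.2.1. Assertion (2) is Proposition 3.4.1. For (3), choose embeddings $X'\subset P$ and $X\subset Q$, and apply Proposition 3.3.1 to the graph of $f$ in $P\times Q$. ∎

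## 4. The Vanishing Theorem

Throughout this section, fix an integer $i$ and an ample line bundle $\mathcal L$ on $\mathfrak P$, with reduction $L$. Put $\Psi=p^i\psi$. The first two parts of Theorem 1.1.2 will be proved for all Cartier $\mathcal D$-modules, whether or not they are unit or holonomic.

### 4.1. Reduction to a Difference Equation

**Theorem 4.1.1.** *For every Cartier $\mathcal D$-module $M$ on $\mathfrak P$ and every $j>0$,*
$$\mathcal H^jW\mathrm{DR}^i(M)=0\qquad\text{and}\qquad H^j(P,W\mathrm{DR}^i(M)\otimes[L])=0.$$

We begin with a form of Serre vanishing.

**Lemma 4.1.2.** *Let $A$ be a $p$-torsion-free coherent $\mathcal D$-module.*

1. *Let $\mathcal E$ be a vector bundle. For $a\gg0$ and all $n$, the sheaf $\mathcal E\otimes A/p^n\otimes\mathcal L^a$ has no higher cohomology, and its global sections lift to $\mathcal E\otimes A\otimes\mathcal L^a$.*
2. *There is an $s$ such that, for all $r\ge0$, the sheaf $\varphi^r_*(A_\omega/p)\otimes\mathcal L^{p^s}$ is generated by $\Gamma(A_\omega\otimes\mathcal L^{p^{s+r}})$.*

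*Proof.* Choose a good filtration on $A/p$. The tangent bundle of $P$ is globally generated, so the associated graded module is a coherent sheaf on $P\times\mathbf A^h$ for some $h$. Serre vanishing over $\mathbf A^h$ gives one bound $a_0\geq1$ that works for all graded pieces. It therefore works for all steps of the filtration, and for $A/p$. Assertion (1) follows by dévissage and completeness.

For (2), take $\mathcal E=\Omega^N$ and $p^s\ge a_0+N$. Let $G\subset A_\omega/p$ be a step of the filtration. For $1\le j\le N$,
$$H^j(\varphi_*^rG\otimes\mathcal L^{p^s-j})=H^j(G\otimes\mathcal L^{p^r(p^s-j)})=0.$$
Thus $\varphi^r_*G\otimes\mathcal L^{p^s}$ is $0$-regular for the very ample bundle $\mathcal L$, and so is globally generated. Its sections lift by (1). ∎

**Notation 4.1.3.** Put $B_n=\Gamma(\mathfrak P,M_\omega\otimes\mathcal L^{p^n})$. This is a Banach space with unit ball $B_n^\circ=\Gamma(\mathfrak P,M^\circ_\omega\otimes\mathcal L^{p^n})$. By (1), we have maps $\Psi\colon B_{n+1}\to B_n$. A family of elements of the spaces $B_n$ is *bounded* if one power of $p$ carries all of them into the unit balls.

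The bundle $\mathcal L^{p^n}/p^n$ has a connection for which $p^n$th powers of sections are horizontal. Write
$$C_n(A)=R\Gamma\big(P,\mathrm{DR}(A/p^n\otimes\mathcal L^{p^n})\big).$$
Since $w_n([g])=g^{p^n}$, we have
$$H^j(P,\mathrm{DR}(M)^w\otimes[L])=\Big(\prod_nH^jC_n(M^\circ)\Big)[1/p].\tag{4}$$
Any finite set of factors can be omitted from this product. By Lemma 4.1.2, the group (4) vanishes for $j>0$. For $j=0$, its elements are represented by bounded sequences $b_n\in B_n$.

The global assertion of Theorem 4.1.1 therefore says that $1-\Psi S$ is surjective on this last group. It suffices to find, for each class, a representative $(b_n)$ and a bounded solution of
$$x_n-\Psi x_{n+1}=b_n.\tag{5}$$

### 4.2. Bounded Backward Orbits

**Definition 4.2.1.** An *orbit* in $M$ is a bounded sequence $a_n\in B_n$, indexed by $n\ge s$ for some $s\geq0$, with $\Psi a_{n+1}=a_n$. Its *initial term* $a_s$ defines a map $(\Omega^N\otimes\mathcal L^{p^s})^{-1}\to M$.

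We call $M$ *expanding* if the images of the initial terms of its orbits generate it over $\mathcal D_{\mathbf Q}$. We call $M$ *contracting* if $\Psi^r(M^\circ_\omega)\subset pM^\circ_\omega$ for some $r\geq1$.

**Proposition 4.2.2.** *Every Cartier $\mathcal D$-module has a finite filtration by Cartier submodules whose graded pieces are expanding or contracting.*

The essential step is the construction of one nonzero orbit.

**Lemma 4.2.3.** *If $M$ is not contracting, then it has an orbit with nonzero initial term.*

*Proof.* Let $c_r$ be the least integer with $p^{c_r}\Psi^r(M_\omega^\circ)\subset M^\circ_\omega$. By hypothesis, $c_r\ge0$ for all $r$. There is a constant $C\ge0$ such that infinitely many $r$ satisfy
$$c_t\le c_r+C\quad\text{for all }t\le r.\tag{6}$$
Indeed, if $(c_r)$ is bounded, take $C$ to be its maximum. Otherwise take $C=0$ and use the indices at which a new maximum is reached.

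Choose $s$ as in Lemma 4.1.2(2), and let $r$ satisfy (6). The $\mathcal O$-linear map
$$p^{c_r}\Psi^r\colon\varphi^r_*(M_\omega^\circ/p)\to M^\circ_\omega/p$$
is nonzero. Hence some $b\in B^\circ_{s+r}$ satisfies $p^{c_r}\Psi^rb\notin pB_s^\circ$. Set
$$a_{s+t}=p^{c_r+C}\Psi^{r-t}b\qquad(0\le t\le r).$$
By (6), these elements lie in the unit balls. We have thus found arbitrarily long finite orbits in the unit balls with $a_s\notin p^{C+1}B^\circ_s$.

To pass to the limit, let $Z_n$ be the closure of $B_n^\circ\cap\Psi(B^\circ_{n+1})$ in $B_n$. By Proposition 2.2.2 and the properness of $\mathfrak P$, the image of $Z_n$ in $B_n^\circ/p^e$ has finite length for every $e$. So $Z_n$ is a linearly compact $W$-module. The same holds for $Z=\prod_{n\ge s}Z_n$, where $W$ acts on the $n$th factor through $\sigma^n$.

Let $E_t\subset Z$ be the closed submodule defined by the equations $a_n=\Psi a_{n+1}$ for $s\le n<s+t$. The finite orbits above show that each $E_t$ has nonzero image in $B_s^\circ/p^{C+1}$. These images decrease and have finite length, so they contain a common nonzero element $z$. The preimages of $z$ in the $E_t$ form a decreasing sequence of nonempty closed cosets in $Z$. By linear compactness they have a common point, which is the required orbit. ∎

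**Lemma 4.2.4.** *The $\mathcal D_{\mathbf Q}$-submodule $M'\subset M$ generated by the initial terms of all orbits is an expanding Cartier submodule.*

*Proof.* The module $M'$ is coherent by Noetherianity. Let $G\subset M_\omega$ be the $\mathcal O$-submodule generated by the images of the initial terms $a_s\colon\mathcal L^{-p^s}\to M_\omega$.

We first show that $\psi(G)\subset G$. For $t\gg0$, the sheaf $\varphi_*(\mathcal L^{-p^s})\otimes\mathcal L^{p^t}$ is generated by its global sections $u\in\Gamma(\mathcal L^{p^{t+1}-p^s})$. For such a section, (1) shows that
$$\Psi(ua_s),\quad ua_s,\quad\varphi(u)a_{s+1},\quad\varphi^2(u)a_{s+2},\quad\dots$$
is an orbit indexed by $n\ge t$. The initial terms of these orbits generate $\Psi(a_s\mathcal L^{-p^s})$, which proves the claim.

By duality for the finite flat map $\varphi$, a section $\xi$ of $(\varphi^*(M/M'))_\omega$ vanishes if $\mathrm{Tr}(f\xi)=0$ for all functions $f$. Therefore the composite
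$$M_\omega\xrightarrow{\gamma}(\varphi^*M)_\omega\to(\varphi^*(M/M'))_\omega$$
kills $G$. Being $\mathcal D$-linear, it kills $M'_\omega$. Thus $\gamma(M')\subset\varphi^*M'$.

Every tail of an orbit is again an orbit, so all orbits in $M$ lie in $M'$. They are bounded for the lattice $M'\cap M^\circ$. Hence $M'$ is expanding. ∎

*Proof of Proposition 4.2.2.* By the two lemmas, a module that is not contracting has a nonzero expanding submodule. Pass to the quotient and repeat. The process stops by Noetherianity. ∎

### 4.3. The Proof of Theorem 4.1.1

The functor $W\mathrm{DR}^i$ is exact, so the assertions are stable under extensions. By Proposition 4.2.2, we may assume that $M$ is contracting or expanding. We treat the global assertion first.

If $M$ is contracting, then $x_n=\sum_{r\ge0}\Psi^rb_{n+r}$ converges and gives a bounded solution of (5).

Suppose that $M$ is expanding. Choose finitely many orbits $(a^\nu_n)_{n\ge s_\nu}$ whose initial terms generate $M$, and let $M^\circ$ be the lattice that these terms generate. We obtain an exact sequence of torsion-free coherent $\mathcal D$-modules
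$$0\to A\to\mathcal D\otimes\mathcal F\to M^\circ\to0,\qquad\Omega^N\otimes\mathcal F=\bigoplus_\nu\mathcal L^{-p^{s_\nu}}.$$
For $n\gg0$, Lemma 4.1.2 gives $H^1C_n(A)=0$. The inclusion of $\Omega^N\otimes\mathcal F$ in $\mathrm{DR}(\mathcal D\otimes\mathcal F)$ is a quasi-isomorphism modulo $p^n$. Hence, for $n\gg0$, every class in $H^0C_n(M^\circ)$ is represented by an element
$$b_n=\sum_\nu u_{n,\nu}\,a^\nu_{s_\nu},\qquad u_{n,\nu}\in\Gamma(\mathfrak P,\mathcal L^{p^n-p^{s_\nu}}).$$
It therefore suffices to solve (5) for sequences of this form, with $b_n=0$ for small $n$. Put
$$b_{n,r}=\sum_\nu\varphi^r(u_{n,\nu})\,a^\nu_{s_\nu+r}\in B_{n+r}.$$
This family is bounded uniformly in $n$ and $r$, because the $u_{n,\nu}$ are integral and only finitely many orbits occur. Moreover $b_{n,0}=b_n$ and $\Psi b_{n,r+1}=b_{n,r}$. Thus
$$x_n=-\sum_{t<n}b_{t,n-t}$$
is a bounded solution of (5).

For the local assertion, take a small open $U$ and trivialize $\mathcal L$ on it by a monomial. Use the same formulas with sections over $U$, restricting the chosen global orbits to $U$. Affine acyclicity replaces Lemma 4.1.2(1). We obtain $H^j(U,W\mathrm{DR}^i(M))=0$ for $j>0$, as required. ∎

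### 4.4. Negative Twists and Nonvanishing

**Proposition 4.4.1.** *If $M$ is the root of a holonomic module, then $H^j(P,W\mathrm{DR}^i(M)\otimes[L]^{-1})=0$ for $j<0$.*

*Proof.* By (P3), flatness and finite generation, $\mathcal Ext^j(\varphi^{m*}M,\mathcal D^{(m)}_{\mathbf Q})=0$ for $j\neq N$ and $m\gg0$. The equivalence $\varphi^{m*}$ carries $\mathcal D_{\mathbf Q}$ to a locally projective module. Hence $\mathcal Ext^j(M,\mathcal D_{\mathbf Q})=0$ for $j\ne N$.

The dual complex $\mathbf DM^\circ$ is therefore built from a torsion-free coherent module $A$ in degree zero and finitely many shifts of modules killed by a power of $p$. By Lemma 4.1.2, $C_n(A)$ lies in degrees $\le0$ for $n\gg0$. So one power of $p$ kills $H^jC_n(\mathbf DM^\circ)$ for all $j>0$ and $n\gg0$, where reduction modulo $p^n$ is derived.

By (P3), the same power kills $H^j(P,\mathrm{DR}(M^\circ/p^n\otimes\mathcal L^{-p^n}))$ for $j<0$ and $n\gg0$. The analogue of (4) for $L^{-1}$ now places $R\Gamma(P,\mathrm{DR}(M)^w\otimes[L]^{-1})$ in degrees $\ge0$. The fiber of $1-\Psi S$ also lies in degrees $\geq0$. ∎

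**Proposition 4.4.2.** *If $\mathcal M$ is a nonzero holonomic $F$-module, then $\mathcal H^0\mathrm{DR}(\mathcal M)\ne0$.*

*Proof.* Work near a generic point $\eta$ of the support. By (P4), $\mathrm{DR}(\mathcal M)\simeq\mathrm{DR}(E)$ there, for a nonzero convergent $F$-isocrystal $E$ on a smooth affine formal scheme $\mathfrak Y$ of dimension $d$. After shrinking, $E$ has a nonzero isoclinic quotient. Since $\mathcal H^0\mathrm{DR}$ is right exact, we may replace $E$ by this quotient.

A power of Frobenius, divided by a power of $p$, is then a unit-root structure on $E$. So $E$ has a lattice $E^\circ$ whose connection is étale locally trivial modulo each $p^n$. (For these results of Katz and Crew, see [Kd, §§3–4].) The sheaf $\mathcal H^0\mathrm{DR}(E^\circ/p^n)$ is thus étale locally a sum of copies of $W_n\Omega^d$. Its stalk $T_n$ at $\eta$ has exponent exactly $p^n$.

The complete group $\Gamma=\Gamma(\mathfrak Y,\Omega^d\otimes E^\circ)$ generates $T_n$ over $W_n\mathcal O_\eta$. If $\mathcal H^0\mathrm{DR}(E)_\eta$ vanished, then $\Gamma$ would be the union over $e$ of the closed subgroups
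$$\{\xi\in\Gamma: p^e\xi=0\text{ in every }T_n\}.$$
By Baire's theorem one of them would be open. A single power of $p$ would then kill all the $T_n$, a contradiction. ∎

*Proof of Theorem 1.1.2.* By Proposition 3.1.3, we may replace $L$ by $L^{p^r}$ and assume that it is very ample. By Remark 3.3.2, we may use the embedding that it defines. Assertions (1)–(3) then follow from Theorem 4.1.1 and Proposition 4.4.1.

If every $\mathcal H^0W\mathrm{DR}^i(\mathcal M)$ vanished, the finite filtration would place $\mathrm{DR}(\mathcal M)$ in degrees $<0$. By Proposition 4.4.2, this forces $\mathcal M=0$. ∎

## 5. Applications

It remains to combine the preceding results with the known structure of direct images of holonomic modules.

### 5.1. The Decomposition Theorem

*Proof of Theorem 1.1.3.* Embed $X$ in $P\times Q$ over $X'\subset P$, where $Q$ is a projective space with coordinates $y_a$. Let $C$ be the complex from the proof of Proposition 3.3.1.

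The Čech cocycle $\eta=(d\log(y_a/y_b))$ represents the hyperplane class, and cup product gives a map $\eta\colon C\to C[2]$. Since $\varphi^*\eta=p\eta$, formula (1) gives $p\psi\eta=\eta\psi$. So $\eta$ induces maps $W\mathrm{DR}^i(C)\to W\mathrm{DR}^{i+1}(C)[2]$.

Consider the filtered complex $G=\bigoplus_iRf_*W\mathrm{DR}^i(\mathcal M)$. Its graded pieces are $E_j[-j]$, where $E_j=\bigoplus_iW\mathrm{DR}^i(\mathcal H^jf_+\mathcal M)$. The operator $\eta$ sends $G_{\le j}$ to $G_{\le j+2}[2]$. By (P5) and Theorem 2.1.2, it induces isomorphisms $\eta^j\colon E_{-j}\simeq E_j$.

We now use Deligne's argument [De]. For any complex $T$ of $W\mathcal O_{X'}$-modules, the spectral sequence
$$\mathrm{Hom}(T,E_j[a])\Rightarrow\mathrm{Hom}(T,G[a+j])$$
carries an action of $\eta$. Suppose that its differentials vanish before $d_r$, where $r\ge2$. Let $x$ be a primitive element of row $-j$, so that $\eta^{j+1}x=0$. Then $\eta^{j+1}d_rx=0$. Since $d_rx$ lies in row $-j-r+1$, on which $\eta^{j+1}$ is injective, we get $d_rx=0$. Primitive elements generate under $\eta$, so $d_r=0$.

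Thus the spectral sequence degenerates for every $T$. Taking $T=E_j[-j]$ gives a section of $G_{\le j}\to E_j[-j]$. The filtration of $G$ therefore splits, and so does that of each summand indexed by $i$. ∎

### 5.2. Intersection Cohomology and Local Vanishing

*Proof of Corollary 1.1.4.* Let $\mathrm{IC}_X$ be the intermediate extension of the constant coefficient on the smooth locus. Then $IH^n(X)=H^{n-d}(X,\mathrm{DR}(\mathrm{IC}_X))(-d)$. Define
$$IW\Omega^i_X=W\mathrm{DR}^{i-d}(\mathrm{IC}_X)[i-d].$$
Theorems 1.1.1 and 1.1.2 give all the assertions except the last.

For a resolution $f$ over a finite field, $\mathcal H^0f_+\mathcal B_Y$ is semisimple after forgetting Frobenius, by (P5). It is therefore the direct sum of $\mathrm{IC}_X$ and its largest submodule with nowhere dense support. This decomposition is canonical, so it respects Frobenius. Now apply Theorem 1.1.3. ∎

*Proof of Corollary 1.1.5.* Put $d=\dim Y$ and $\delta=\dim(Y\times_XY)$. The usual dimension count for perverse sheaves applies in the formalism (P4), as follows.

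Choose smooth connected strata $Z\subset X$ such that the fiber dimension $h$ is constant on $Z$ and the extraordinary restriction of $f_+\mathcal B_Y$ to $Z$ has smooth cohomology. At a closed point of $Z$ with nonempty fiber, the costalk of $f_+\mathcal B_Y$ is the shifted rigid homology of that fiber. Its lowest nonzero degree is $d-2h$. The restriction to $Z$ therefore begins in degree $d-2h-\dim Z$. Minimizing over the strata shows that $f_+\mathcal B_Y$ begins in degree $d-\delta$. By self-duality, its highest nonzero cohomology module lies in degree $\delta-d$.

Extend $f$ to a morphism of projective varieties $\bar f\colon\bar Y\to\bar X$ with $\bar f^{-1}(X)=Y$. Apply Theorem 1.1.1 to $\mathrm{IC}_{\bar Y}$ and restrict to $X$. We find that $Rf_*W\Omega^i_Y[1/p][d-i]$ has a finite filtration with graded pieces
$$W\mathrm{DR}^{i-d}(\mathcal H^a\bar f_+\mathrm{IC}_{\bar Y})|_X[-a],\qquad a\le\delta-d.$$
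By Theorem 1.1.2(1), it lies in degrees $\le\delta-d$. This gives the vanishing for $i+j>\delta$.

Its cohomology sheaf in degree $\delta-d$ surjects onto $\mathcal H^0W\mathrm{DR}^{i-d}(\mathcal H^{\delta-d}\bar f_+\mathrm{IC}_{\bar Y})|_X$. This sheaf is nonzero for some $i$, because the proof of Proposition 4.4.2 applies at every generic point of the support. So the bound is attained. ∎
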